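\documentclass[12pt,centertags]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Cor}[Prop]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Gp}{\dot{\mathbb{G}}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cu}{\mathcal{C}}
\newcommand{\dvh}{\dv_{H}}
\newcommand{\eps}{\varepsilon}
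\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\dx}{\,dx}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\inp}[2]{\langle #1,#2\rangle}

\title{On optimal regularity for quasilinear systems in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, in every Carnot group, the optimal interior H\"older regularity of vector-valued minimizers of smooth uniformly convex integrals with quadratic growth. In this respect a group of step $s$ and homogeneous dimension $Q$ behaves like the Euclidean space of dimension $Q-2s+2$. In particular, all minimizers are locally Lipschitz exactly when the group is $\R$, $\R^2$ or the first Heisenberg group, and all minimizers are continuous exactly when $Q\le 2s+2$. In every other group there are unbounded minimizers.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

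Scalar solutions of quasilinear equations in the Heisenberg group are locally Lipschitz. This was proved by Zhong \cite{Zhong} for growth of $p$-Laplacian type and by Mukherjee \cite{Muk} under Lieberman's general growth conditions. The subject of this paper is how much regularity remains for systems, in the Heisenberg groups and in all other Carnot groups. This is the vectorial form of Hilbert's nineteenth problem.

Let $\G$ be a Carnot group of step $s$ and homogeneous dimension $Q$, with horizontal vector fields $X_1,\dots,X_m$. In an open set $\Om\subset\G$ we study the system
\begin{equation}\label{eq:sys}
\dvh\A(\X u)=\sum_{i=1}^m X_i\big(\A_i(\X u)\big)=0,
\end{equation}
where $u:\Om\to\R^N$ and $\X u=(X_1u,\dots,X_mu)\in\R^{N\times m}$. The structure condition is
\begin{equation}\label{eq:str}
\inp{\A(z)-\A(w)}{z-w}\ge|z-w|^2,\qquad |\A(z)-\A(w)|\le L|z-w|
\end{equation}
for all $z,w\in\R^{N\times m}$ and some $L\ge1$. The main example is $\A=DF$ with
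\begin{equation}\label{eq:F}
F\in C^\infty(\R^{N\times m}),\qquad \mathrm{Id}\le D^2F\le L\,\mathrm{Id}.
\end{equation}
In this case the weak solutions of \eqref{eq:sys} are the local minimizers of
\begin{equation}\label{eq:I}
\int_\Om F(\X u)\dx .
\end{equation}

In $\R^n$ the picture is classical. Solutions have H\"older continuous gradients if $n\le2$, by Morrey's theorem \cite{Morrey}, and they are H\"older continuous if $n\le4$, see Campanato \cite{Camp}. The first singular minimizer under \eqref{eq:F} is due to Ne\v{c}as \cite{Necas}. \v{S}ver\'ak and Yan \cite{SY} found non-Lipschitz minimizers for $n=3$ and unbounded ones for $n=5$, and Mooney and Savin \cite{MS} found a singular minimizer with $n=3$ and $N=2$.

In the sub-elliptic setting, the known results on everywhere regularity concern mostly the scalar case. We refer to \cite{Cap1,Cap2} for quadratic growth, to \cite{Zhong,Muk,MZ,CM} for degenerate equations in step two, and to the survey \cite{CCZ}. For systems, partial regularity was obtained by Capogna and Garofalo \cite{CG}, Shores \cite{Shores} and F\"oglein \cite{Fog}. The Euclidean counterexamples can be lifted to $\G$ through the projection $\G\to\R^m$. Such examples see only the rank $m$, and in rank two there are none.

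We show that the answer is governed by the number $Q-2s$. Our first theorem is the following estimate, in which $(\cdot)_B$ denotes the mean over $B$.

\begin{Thm}\label{thm:decay}
There are constants $\alpha,c>0$, depending only on $\G$, $N$ and $L$, with the following property. If $u\in HW^{1,2}(\Om,\R^N)$ is a weak solution of \eqref{eq:sys} with the structure condition \eqref{eq:str}, then
\begin{equation}\label{eq:decay}
\int_{B_r}|\X u-(\X u)_{B_r}|^2\dx\le c\Big(\frac rR\Big)^{2s+\alpha}\int_{B_R}|\X u-(\X u)_{B_R}|^2\dx
\end{equation}
for all concentric balls $B_r\subset B_R\subset\Om$.
\end{Thm}

The estimate allows $|\X u|^2$ to blow up like $\|x\|^{-\mu}$ only for $\mu<Q-2s$, where $\|\cdot\|$ is a homogeneous norm. Our main result is that each of these rates occurs, in every Carnot group. The construction works for all growth exponents.

\begin{Thm}\label{thm:sing}
Let $1<p<\infty$ and $0<\mu<Q-2s$. There are an integer $N$, a constant $L$, an integrand $F\in C^1(\R^{N\times m})\cap C^\infty(\R^{N\times m}\setminus\{0\})$ with
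\begin{equation}\label{eq:Fp}
|z|^{p-2}\,\mathrm{Id}\le D^2F(z)\le L|z|^{p-2}\,\mathrm{Id}\qquad\text{for }z\ne0,
\end{equation}
and a map $u\in C^\infty(\G\setminus\{0\},\R^N)\cap HW^{1,p}_\loc(\G,\R^N)$ which is a local minimizer of \eqref{eq:I} in $B_1(0)$, such that
\begin{equation}\label{eq:rate}
u(\delta_\varrho x)=\varrho^{1-\mu/p}u(x),\qquad c^{-1}\|x\|^{-\mu}\le|\X u(x)|^p\le c\,\|x\|^{-\mu}
\end{equation}
for some $\varrho,c>1$ and all $x\neq0$. If $p=2$, then $F$ can be chosen to satisfy \eqref{eq:F}.
\end{Thm}

Together, the two theorems give a complete classification. H\"older continuity is understood with respect to the Carnot--Carath\'eodory metric, and the \emph{type} of $\G$ is the list of the dimensions of its layers.

\begin{Cor}\label{cor:class}
Let $d=Q-2s+2$, and consider the local minimizers of \eqref{eq:I} under the condition \eqref{eq:F}, with $N$ and $L$ arbitrary.
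\begin{enumerate}
\item If $d\le2$, that is, if $\G$ is $\R$, $\R^2$ or $\hh^1$, then $\X u$ is locally H\"older continuous for every minimizer.
\item If $d=3$, that is, if $\G$ is $\R^3$, $\hh^1\times\R$ or the Engel group, then every minimizer belongs to $C^{0,\beta}_\loc$ for some $\beta>1/2$. No $\beta>1/2$ works for all minimizers.
\item If $d=4$, that is, if $\G$ has type $(4)$, $(4,1)$ or $(3,1,1)$, then every minimizer belongs to $C^{0,\beta}_\loc$ for some $\beta>0$. No $\beta>0$ works for all minimizers.
\item In every other Carnot group, some minimizers are not locally bounded.
\end{enumerate}
The positive assertions hold for all weak solutions of \eqref{eq:sys} under \eqref{eq:str}.
\end{Cor}

Thus Morrey's theorem extends to exactly one non-abelian Carnot group. With only two horizontal vector fields, Lipschitz continuity fails in the Engel group. Local boundedness fails in the group of type $(2,1,2)$ and in every group of step at least four.

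As in \cite{SY,MS}, we prove Theorem \ref{thm:sing} by prescribing $F$ and $DF$ on the image of the gradient and then extending $F$ to a convex function. The examples in those papers are explicit and rely on rotational symmetry, which a general Carnot group lacks. Instead we assemble the minimizer from compactly supported oscillating blocks. The convexity of a single block cannot be nonnegative everywhere. We move its negative part along broken horizontal lines and spread it over a ball of large radius $R$. There it has size $R^{\mu+2s-Q}$ relative to the blocks of scale $R$, so it can be absorbed when $\mu<Q-2s$.

Section \ref{sec:prelim} contains notation and standard facts. Theorem \ref{thm:decay} is proved in Section \ref{sec:decay}, by induction on the step. Theorem \ref{thm:sing} and Corollary \ref{cor:class} are proved in Section \ref{sec:sing}.

We point out three limitations. The target dimension $N$ in Theorem \ref{thm:sing} is large and we do not estimate it. We prove optimality of the range of $\mu$ only for $p=2$. Finally, our integrands are not functions of $|z|$ alone, so the examples say nothing about the $p$-Laplace system, whose regularity in $\hh^k$ is posed as a problem in \cite{CCZ}.

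\section{Preliminaries}\label{sec:prelim}

The letters $c$ and $C$ stand for positive constants that can change between occurrences. We write $f\approx g$ if $f/g$ lies between two such constants.

\subsection{Carnot groups}
A general reference is \cite{BLU}. The Lie algebra of $\G$ is $\g=V_1\oplus\dots\oplus V_s$, where $[V_1,V_k]=V_{k+1}$, $V_s\ne0$ and $V_{s+1}=0$. We put
\[
m_k=\dim V_k,\qquad m=m_1,\qquad n=\sum_k m_k,\qquad Q=\sum_k k\,m_k .
\]
We identify $\G$ with $\g$ by the exponential map. The identity is then $0$, and Lebesgue measure is a bi-invariant Haar measure. Let $x^{(k)}$ be the component of $x$ in $V_k$. The projection $\pi x=x^{(1)}$ is a homomorphism onto $V_1=\R^m$, and the dilations $\delta_rx=\sum r^kx^{(k)}$, $r\ne0$, are automorphisms. With $|\cdot|$ a Euclidean norm for which the layers are orthogonal, we set
\[
\|x\|=\max_k|x^{(k)}|^{1/k},\qquad B_r(x_0)=\{x_0\cdot x:\|x\|<r\}.
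\]
These balls have measure $cr^Q$ and are comparable to Carnot--Carath\'eodory balls, so the choice between the two families does not affect \eqref{eq:decay}.

For $a\in\g$, the left and right invariant vector fields are
\[
X_av(x)=\frac{d}{dt}\Big|_{t=0}v\big(x\cdot(ta)\big),\qquad Y_av(x)=\frac{d}{dt}\Big|_{t=0}v\big((ta)\cdot x\big).
\]
We write $X_i=X_{e_i}$ for an orthonormal basis $e_1,\dots,e_m$ of $V_1$. Every $X_a$ commutes with every $Y_b$. For $\xi\in V_1^*$ we have $X_a(\xi\circ\pi)=\xi(\pi a)$. For $a\in V_s$, the field $X_a=Y_a$ is the Euclidean derivative in the direction $a$. We denote by $Tv$ the gradient of $v$ in the variable $x^{(s)}$ and by $\nabla v$ the full Euclidean gradient. For $\tau:\G\to V_1$ we put $\dvh\tau=\sum_iX_i\tau_i$, so that $\dvh(\psi e)=X_e\psi$ for $e\in V_1$.

\subsection{Horizontal Sobolev spaces}
The space $HW^{1,p}(\Om)$ consists of all $v\in L^p(\Om)$ with $\X v\in L^p(\Om)$. We use three standard inequalities. Jerison's Poincar\'e inequality \cite{Jer} and a chaining argument give, for each $\kappa>1$,
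\begin{equation}\label{eq:poin}
\int_{B_r}|v-(v)_{B_r}|^2\dx\le c(\G,\kappa)\,r^2\int_{B_{\kappa r}}|\X v|^2\dx .
\end{equation}
If $Q>2$ and $v$ has compact support, we have the Sobolev inequality \cite{Fol}
\begin{equation}\label{eq:sob}
\|v\|_{L^{2Q/(Q-2)}}\le c\,\|\X v\|_{L^2}.
\end{equation}
If $v$ is supported in $B_1(0)$, we have the sub-elliptic estimate \cite{Fol,RS}
\begin{equation}\label{eq:sub}
\|v\|_{H^{1/s}(\R^n)}\le c\big(\|v\|_{L^2}+\|\X v\|_{L^2}\big).
\end{equation}
We also use Campanato's criterion \cite{MaSe}. If $0<\beta<1$ and $\int_{B_r}|v-(v)_{B_r}|^2\dx\le Cr^{Q+2\beta}$ for all small balls, locally uniformly, then $v\in C^{0,\beta}_\loc$.

\subsection{Sub-elliptic systems}
A map $u\in HW^{1,2}(\Om,\R^N)$ is a weak solution of \eqref{eq:sys} if $\int_\Om\inp{\A(\X u)}{\X\varphi}\dx=0$ for all $\varphi\in C_0^\infty(\Om,\R^N)$. Left translates of $u$ and the rescalings $r^{-1}u\circ\delta_r$ solve the same system. Moreover, for $z\in\R^{N\times m}$, $u_0\in\R^N$ and $\kappa>0$, the map
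\begin{equation}\label{eq:normal}
\kappa\,\big(u(x)-u_0-z\,\pi x\big)
\end{equation}
solves the system associated with $w\mapsto\kappa\big(\A(z+w/\kappa)-\A(z)\big)$. This field vanishes at $0$ and satisfies \eqref{eq:str} with the same $L$.

\section{Decay of the horizontal gradient}\label{sec:decay}

In this section, balls are centred at $0$ and $u\in HW^{1,2}(B_1,\R^N)$ is a weak solution of \eqref{eq:sys}. Constants depend only on $\G$, $N$ and $L$ unless stated otherwise. The excess
\[
E(r)=E(u,r)=\min_z\int_{B_r}|\X u-z|^2\dx=\int_{B_r}|\X u-(\X u)_{B_r}|^2\dx
\]
is nondecreasing in $r$.

\subsection{A Caccioppoli type inequality}
The following lemma is proved by iterating fractional difference quotients, a method used for these equations by Capogna \cite{Cap1,Cap2}.

\begin{Lem}\label{lem:cacc}
For every $a\in\g$ we have $Y_au\in HW^{1,2}_\loc(B_1)$ and
\begin{equation}\label{eq:cacc}
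\int\eta^2|\X Y_au|^2\dx\le4L^2\int|Y_au|^2|\X\eta|^2\dx\qquad\text{for all }\eta\in C_0^\infty(B_1).
\end{equation}
Moreover,
\begin{equation}\label{eq:W12}
\int_{B_{1/2}}\big(|\nabla u|^2+|\nabla\X u|^2\big)\dx\le c\int_{B_1}|\X u|^2\dx .
\end{equation}
\end{Lem}

\begin{proof}
Let $|a|=1$ and $\Delta_tv(x)=v((ta)\cdot x)-v(x)$. Subtract the systems for $u$ and for its left translate, and test with $\eta^2\Delta_tu$. For small $t$, \eqref{eq:str} gives
\begin{equation}\label{eq:caccdiff}
\int\eta^2|\X\Delta_tu|^2\dx\le4L^2\int|\Delta_tu|^2|\X\eta|^2\dx .
\end{equation}
By \eqref{eq:normal} and \eqref{eq:poin} we may assume that $\|\X u\|_{L^2(B_1)}=1$ and $\|u\|_{L^2(B_{7/8})}\le c$. Fix an irrational $\beta\in(0,1/s)$. From \eqref{eq:sub} and interpolation between $L^2$ and $H^1$ we obtain
\[
\|\Delta_tv\|_{L^2(B_\rho)}\le c(\rho,\rho')\,|t|^\beta\|v\|_{HW^{1,2}(B_{\rho'})}
\]
for $\rho<\rho'\le1$ and small $t$.

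Suppose that $\|\Delta_tu\|_{L^2}\le c|t|^{k\beta}$ on some ball, as is the case on $B_{5/6}$ for $k=0$. Taking $v=\Delta_tu$ and using \eqref{eq:caccdiff}, we get $\|\Delta_t\Delta_tu\|_{L^2}\le c|t|^{(k+1)\beta}$ on any smaller ball. Since $2\Delta_t=\Delta_{2t}-\Delta_t\Delta_t$, on that ball
\[
\|\Delta_tu\|_{L^2}\le2^{-l}\|\Delta_{2^lt}u\|_{L^2}+c\sum_{j=0}^{l-1}2^{-j}|2^jt|^{(k+1)\beta}\le c|t|^{\min\{1,(k+1)\beta\}},
\]
where $l$ is chosen so that $2^l|t|$ is comparable to a small fixed number. After finitely many steps we reach $\|\Delta_tu\|_{L^2(B_{3/4})}\le c|t|$, so $\|Y_au\|_{L^2(B_{3/4})}\le c$.

The fields $Y_a$ span every tangent space. Hence $\nabla u\in L^2(B_{3/4})$, and by translation and scaling $\nabla u\in L^2_\loc(B_1)$. Dividing \eqref{eq:caccdiff} by $t^2$ and letting $t\to0$ gives \eqref{eq:cacc}. Finally, \eqref{eq:W12} follows because $Y_a\X u=\X Y_au$.
\end{proof}

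\subsection{Vertical and horizontal estimates}
The derivatives along the last layer are estimated by Widman's hole-filling argument \cite{Wid}.

\begin{Lem}\label{lem:vert}
Let $s\ge2$. There is $\alpha_1>0$ such that
\[
\int_{B_r}|Tu|^2\dx\le c\,r^{2+\alpha_1}E(1)\qquad\text{for }0<r\le1/2.
\]
\end{Lem}

\begin{proof}
Subtracting $z\,\pi x$ from $u$ does not change $Tu$, so \eqref{eq:W12} gives $\int_{B_{1/2}}|Tu|^2\dx\le cE(1)$. We have $Q\ge4$; put $q=2Q/(Q-2)$. For $r\le1/4$, take $\eta\in C_0^\infty(B_{2r})$ with $\eta=1$ on $B_r$ and $|\X\eta|\le c/r$. By \eqref{eq:sob}, \eqref{eq:cacc} and H\"older's inequality,
\[
\|Tu\|_{L^q(B_r)}\le\frac cr\|Tu\|_{L^2(B_{2r}\setminus B_r)}\le c\,\|Tu\|_{L^q(B_{2r}\setminus B_r)}.
\]
The first inequality gives $\|Tu\|^2_{L^q(B_{1/4})}\le cE(1)$. The two together give $\int_{B_r}|Tu|^q\le\vartheta\int_{B_{2r}}|Tu|^q$ with a fixed $\vartheta<1$. Hence $\|Tu\|^2_{L^q(B_r)}\le cr^{\alpha_1}E(1)$ for $r\le1/4$, and H\"older's inequality gives the claim.
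\end{proof}

When $Tu$ is small, $u$ is close to a solution on the quotient $\G'=\G/V_s$, which is a Carnot group of step $s-1$.

\begin{Lem}\label{lem:hor}
Let $s\ge2$, and suppose that Theorem \ref{thm:decay} holds in $\G'$ with the exponent $\alpha'$. There is a constant $c_0$ such that for every $\theta\in(0,1/2)$,
\[
E(\theta)\le2c_0\,\theta^{2s+\alpha'}E(1)+C(\theta)\int_{B_{1/2}}|Tu|^2\dx .
\]
\end{Lem}

\begin{proof}
First let $v$ be a solution in $B_{1/2}$ with $Tv=0$. The ball $B_r$ is the product of the ball $B_r'\subset\G'$ and $\{|x^{(s)}|<r^s\}$. Thus $v$ is the lift of a solution $v'$ in $B'_{1/2}$, and $E(v,r)$ is a constant multiple of $r^{sm_s}E(v',r)$. Since $sm_s\ge2$, the hypothesis gives
\begin{equation}\label{eq:quot}
E(v,\theta)\le c\,(2\theta)^{sm_s+2(s-1)+\alpha'}E(v,1/2)\le c_0\,\theta^{2s+\alpha'}E(v,1/2).
\end{equation}

Suppose that the lemma fails for this $c_0$ and some $\theta$. Using \eqref{eq:normal}, we find fields $\A_k$ satisfying \eqref{eq:str} and $\A_k(0)=0$, and corresponding solutions $u_k$, such that
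\[
(u_k)_{B_{1/2}}=0,\qquad\int_{B_1}|\X u_k|^2\dx=1,\qquad E(u_k,\theta)>2c_0\theta^{2s+\alpha'}+k\int_{B_{1/2}}|Tu_k|^2\dx .
\]
Along a subsequence, $\A_k$ converges locally uniformly to a field satisfying \eqref{eq:str}. By \eqref{eq:W12} and Rellich's theorem, we may also assume that $u_k\to v$ strongly in $HW^{1,2}(B_{1/2})$. Then $v$ solves the limit system, $Tv=0$, $E(v,1/2)\le1$ and $E(v,\theta)\ge2c_0\theta^{2s+\alpha'}$. This contradicts \eqref{eq:quot}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:decay}}
\begin{proof}
By translation and scaling we may assume that $B_R=B_1$. We use induction on $s$.

The case $s=1$ is Campanato's estimate, and we recall the argument. If $m=1$, then $u$ is affine. If $m\ge2$, apply \eqref{eq:cacc} to $u$ minus a linear map, and use the Poincar\'e inequality on an annulus. This gives $\int_{B_r}|\nabla^2u|^2\le c\int_{B_{2r}\setminus B_r}|\nabla^2u|^2$. Filling the hole and using \eqref{eq:W12}, we get $E(r)\le cr^2\int_{B_r}|\nabla^2u|^2\le cr^{2+\alpha}E(1)$ for $r\le1/2$.

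Now let $s\ge2$, and fix $\theta\in(0,1/2)$ with $2c_0\theta^{\alpha'/2}\le1$. Apply Lemma \ref{lem:hor} to $r^{-1}u\circ\delta_r$, and then use Lemma \ref{lem:vert}. For $r\le1$ we obtain
\[
E(\theta r)\le\theta^{2s+\alpha'/2}E(r)+Cr^{2s-2}\int_{B_{r/2}}|Tu|^2\dx\le\theta^{2s+\alpha'/2}E(r)+Cr^{2s+\alpha_1}E(1).
\]
Iteration along $r=\theta^k$ gives \eqref{eq:decay} for every $\alpha<\min\{\alpha'/2,\alpha_1\}$.
\end{proof}

\section{Singular minimizers}\label{sec:sing}

Throughout this section $0<\mu<Q-2s$, so that $m\ge2$. We write $\Gp=\G\setminus\{0\}$. For functions of $(x,y)\in\G\times\G$, a superscript indicates the variable in which an operator acts.

\begin{Def}
A \emph{block} is a triple $(u,\sigma,h)$ of maps in $C_0^\infty(\Gp)$, with values in $\R^N$, $\R^{N\times m}$ and $\R$ for some $N$, such that every row $\sigma^\nu$ of $\sigma$ satisfies $\dvh\sigma^\nu=0$, and
\begin{equation}\label{eq:exact}
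Y_ah=\inp{\sigma}{Y_a\X u}\qquad\text{for all }a\in\g .
\end{equation}
The \emph{gap} of the block is the function
\begin{equation}\label{eq:gap}
D(x,y)=h(y)-h(x)-\inp{\sigma(x)}{\X u(y)-\X u(x)} .
\end{equation}
\end{Def}

The gaps form a real vector space. Indeed, multiplying $\sigma$ and $h$ by a number multiplies the gap by that number. To add two gaps, we concatenate the components of $u$ and the rows of $\sigma$, and add the functions $h$. By \eqref{eq:exact}, every gap vanishes on the diagonal together with its first derivatives.

The functions $h$ and $\sigma$ play the roles of $F(\X u)$ and $DF(\X u)$, so convexity of $F$ corresponds to $D\ge0$. A nonzero gap always changes sign, because $\int D(x,gx)\dx=0$ for every $g\in\G$. Our aim is a gap whose dilates have a positive sum.

\subsection{Divergence free fields}
For $e,f\in V_1$ and a smooth function $\psi$, define
\begin{equation}\label{eq:curl}
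\cu_{e,f}\psi=(X_f^s\psi)\,e-\Big(\sum_{k=0}^{s-1}(-1)^k\binom sk X_f^{s-1-k}X_{\ad_f^ke}\,\psi\Big)f .
\end{equation}
We have the commutation formula $X_eX_f^s=\sum_{k=0}^s(-1)^k\binom skX_f^{s-k}X_{\ad_f^ke}$, and $\ad_f^se=0$. Therefore
\[
\dvh(\cu_{e,f}\psi)=0 .
\]

The first jet of $\tau:\G\to V_1$ at $y$ is the pair $j_y\tau=(\tau(y),\,a\mapsto X_a\tau(y))$. If $\dvh\tau=0$, this jet lies in the hyperplane
\[
\J=\Big\{(v,\ell)\in V_1\times\mathrm{Hom}(\g,V_1):\ \sum_{i=1}^m\inp{\ell(e_i)}{e_i}=0\Big\}.
\]

\begin{Lem}\label{lem:jets}
Let $\K\subset\Gp$ be compact. There are finitely many fields $\tau_\nu\in C_0^\infty(\Gp,V_1)$ with $\dvh\tau_\nu=0$, and linear functionals $l_\nu(y)$ on $\J$ depending smoothly on $y$ near $\K$, such that
\[
J=\sum_\nu l_\nu(y)[J]\;j_y\tau_\nu\qquad\text{for all }J\in\J .
\]
\end{Lem}

\begin{proof}
Fix $y\in\Gp$. We claim that the jets at $y$ of the fields $\cu_{e_i,e_j}\psi$, with $\psi\in C_0^\infty(\Gp)$, span $\J$. A linear functional on jets has the form $\tau\mapsto\sum_i(P_i\tau_i)(y)$, where $P_i=X_{a_i}+b_i$, $a_i\in\g$ and $b_i\in\R$. Suppose that it annihilates all these fields. Then for $i\ne j$ the differential operator
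\[
P_iX_j^s-P_j\big(X_j^{s-1}X_i+\text{terms of order less than }s\big)
\]
vanishes at $y$. Its symbol of order $s+1$ gives $a_ie_j=a_je_i$ in the symmetric algebra of $\g$. Hence $a_i=\kappa e_i$ for all $i$, with a single number $\kappa$. Subtracting $\kappa\dvh\tau(y)$ from the functional, we may assume that all $a_i$ vanish. The symbol of order $s$ now gives $b_ie_j=b_je_i$, so all $b_i$ vanish. This proves the claim.

By compactness, finitely many of these fields have jets that span $\J$ at every point near $\K$. A smooth family of surjective linear maps has a smooth right inverse, and this provides the $l_\nu$.
\end{proof}

\subsection{Oscillating blocks}
Fix $\phi\in C_0^\infty(\{|g|<1\})$ with $0\le\phi\le1$ and $1-\phi(g)\approx\min\{1,|g|^2\}$. For $\theta\in\R$ put
\[
\zeta(\theta)=\int_1^2\cos(t\theta)\,dt .
\]
Then $1-\zeta(\theta)\approx\min\{1,\theta^2\}$. Integrating $s$ times under the integral sign, we find a function $Z$, bounded together with each of its derivatives, such that $Z^{(s)}=\zeta$.

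Given $\eps>0$, $\Lambda\ge1$ and $\xi\in V_1^*\setminus\{0\}$, we define
\[
\om(g)=\min\big\{1,\ \eps^{-2}|g|^2+\Lambda^2|\pi g|^2\big\},\qquad
\om_\xi(g)=1-\phi(g/\eps)\,\zeta\big(\Lambda\xi(\pi g)\big)\ge0 .
\]
From $1-\phi\zeta=(1-\phi)+\phi(1-\zeta)$ we see that $\om_\xi(g)\approx\min\{1,\eps^{-2}|g|^2+\Lambda^2\xi(\pi g)^2\}$. Hence, for every basis $\xi_1,\dots,\xi_m$ of $V_1^*$,
\begin{equation}\label{eq:basis}
\om_{\xi_1}+\dots+\om_{\xi_m}\approx\om,
\end{equation}
with constants independent of $\eps$ and $\Lambda$. We also have
\begin{equation}\label{eq:omscale}
\om(\delta_tg)\le\max\{1,t^{2s}\}\,\om(g)\qquad\text{for }t>0 .
\end{equation}

\begin{Lem}\label{lem:osc}
Let $e\in V_1$ satisfy $\xi(e)=0$, let $b\in C_0^\infty(\Gp)$, and assume that $|y|>\eps$ on $\supp b$. For every $\Lambda\ge1$ there is a gap $D$ such that
\begin{equation}\label{eq:osc}
\big|D(x,y)-X_eb(y)\,\om_\xi(yx^{-1})\big|\le\frac C\Lambda\,\one_{\supp b}(y)\,\om(yx^{-1})
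\end{equation}
for all $x,y\in\G$, where $C$ does not depend on $\Lambda$.
\end{Lem}

\begin{proof}
All constants in this proof are independent of $\Lambda$. Choose $f\in V_1$ with $\xi(f)=1$, and a compact neighbourhood $\K$ of $\supp b$ on which $|y|>\eps$. For $x\in\G$ and $y\in\K$, put
\[
\Phi=\phi(yx^{-1}/\eps),\qquad\theta=\Lambda\,\xi(\pi x-\pi y),\qquad\psi=\Lambda^{-s}Z(\theta)\,\Phi,\qquad K=\cu^x_{e,f}\psi .
\]
The functions $\Phi(\cdot,y)$ are supported in a fixed compact subset of $\Gp$. On the diagonal, $\Phi=1$ and the first derivatives of $\Phi$ vanish. Since $yx^{-1}$ is unchanged when $x$ and $y$ are multiplied on the right by the same element,
\begin{equation}\label{eq:diag}
X_e^x\Phi+X_e^y\Phi=0 .
\end{equation}

\emph{Step 1: The main term.} Let $O_k$ denote any finite sum of terms $\Lambda^{-j}Z^{(l)}(\theta)\,w(x,y)$, where $j\ge k$ and $w$ is smooth, independent of $\Lambda$ and supported in $\supp\Phi$. We have $X_f^x\theta=\Lambda=-X_f^y\theta$, while the fields $X_{\ad_f^ke}$, $k\ge0$, annihilate $\theta$ in either variable. Thus \eqref{eq:curl} gives
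\begin{equation}\label{eq:K}
K=\Big(\zeta(\theta)\Phi+\frac s\Lambda Z^{(s-1)}(\theta)X_f^x\Phi+O_2\Big)e-\Big(\frac1\Lambda Z^{(s-1)}(\theta)X_e^x\Phi+O_2\Big)f .
\end{equation}
Using \eqref{eq:diag}, and writing $b=b(y)$, we obtain
\begin{equation}\label{eq:divK}
\dvh^y(bK)=\zeta(\theta)\big(X_e^y(b\Phi)+bX_e^x\Phi\big)+O_1=\zeta(\theta)\,\Phi\,X_eb+O_1 .
\end{equation}
On the diagonal we have $\theta=0$, $\zeta(\theta)=1$, $\zeta'(\theta)=0$ and $X_a^x\Phi=0$ for all $a\in\g$. So \eqref{eq:K} also shows that
\begin{equation}\label{eq:jetK}
\big\|\,j_yK(\cdot,y)-(e,0)\big\|_{C^1(\K)}\le C/\Lambda .
\end{equation}

\emph{Step 2: The block.} By polynomial approximation followed by multiplication with a fixed cutoff in $x$, there is a finite sum $\sum_\nu\psi_\nu(x)a_\nu(y)$ within distance $1/\Lambda$ of $\psi$ in $C^{s+3}(\G\times\K)$. Here all factors are smooth, and the $\psi_\nu$ are supported in a fixed compact subset of $\Gp$. With the notation of Lemma \ref{lem:jets}, put
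\begin{align*}
K_1(x,y)&=\sum_\nu a_\nu(y)\,\cu_{e,f}\psi_\nu(x),\qquad\qquad J(y)=(e,0)-j_yK_1(\cdot,y)\in\J,\\
K_2(x,y)&=K_1(x,y)+\sum_\nu l_\nu(y)[J(y)]\,\tau_\nu(x).
\end{align*}
Then $j_yK_2(\cdot,y)=(e,0)$. By \eqref{eq:jetK}, the derivatives of $K_2-K$ of order at most two in $x$ and at most one in $y$ are bounded by $C/\Lambda$.

By construction, $b(y)K_2(x,y)$ is a finite sum $\sum_\nu u^\nu(y)\sigma^\nu(x)$, where $u^\nu,\sigma^\nu\in C_0^\infty(\Gp)$ and $\dvh\sigma^\nu=0$. The identity for the jet says that
\[
\sum_\nu u^\nu\sigma^\nu=b\,e,\qquad\sum_\nu u^\nu\,\nabla\sigma^\nu=0,\qquad\text{and hence}\qquad\sum_\nu(Y_au^\nu)\,\sigma^\nu=(Y_ab)\,e .
\]
Taking the horizontal divergence of the first and of the last identity, we get
\[
\inp{\sigma}{\X u}=X_eb,\qquad\inp{\sigma}{Y_a\X u}=Y_aX_eb .
\]
So $(u,\sigma,X_eb)$ is a block, and its gap is $D(x,y)=X_eb(y)-\dvh^y(bK_2)$.

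\emph{Step 3: The error.} By \eqref{eq:divK} and the bound for $K_2-K$,
\[
D(x,y)-X_eb(y)\,\om_\xi(yx^{-1})=\rho\big(x,y,\theta(x,y)\big),
\]
where $\rho(x,y,\theta)$ vanishes for $y\notin\supp b$, and $\rho(\cdot,y,\cdot)$ has norm at most $C/\Lambda$ in $C^2(\G\times\R)$. Fix $y\in\supp b$. The left hand side and its gradient in $x$ vanish at $x=y$, and the map $x\mapsto(x,\theta(x,y))$ is affine. Taylor's formula along the Euclidean segment from $y$ to $x$ therefore gives
\[
|\rho(x,y,\theta(x,y))|\le\frac C\Lambda\min\{1,|x-y|^2+\theta(x,y)^2\}.
\]
Since $\min\{1,|x-y|\}\approx\min\{1,|yx^{-1}|\}$ for $y$ in a compact set, \eqref{eq:osc} follows.
\end{proof}

\subsection{Spreading along broken lines}
We first choose the directions. Let $V_1^+$ be the open half-space of horizontal vectors with positive first coordinate. There are $f_1,\dots,f_n\in V_1^+$ such that the polynomial map
\[
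t\mapsto(t_1f_1)\cdots(t_nf_n)
\]
has a Jacobian which is not identically zero. This is the usual argument for Chow's theorem, see \cite{Kre}. If a product of $k<n$ factors has rank $k$ somewhere, it locally parametrizes a submanifold of dimension $k$. Since $V_1^+$ generates $\g$, some $X_f$ with $f\in V_1^+$ fails to be tangent to this submanifold at some point, and we take $f_{k+1}=f$.

After multiplying the $f_l$ by generic positive numbers, we may assume that the Jacobian is nonzero at all points of $\{1,\dots,s\}^n$. Choose $f_l'\in V_1^+$ close to $f_l$ and not parallel to it, and then a short compact interval $I\subset(0,\infty)$ around $1$. We can do this so that each of the finitely many maps
\begin{equation}\label{eq:Pi}
\Pi(t)=(t_1a_1)\cdots(t_na_n),\qquad a_l\in\{f_l',f_l,2f_l,\dots,sf_l\},
\end{equation}
is a diffeomorphism on a neighbourhood of $I^n$.

For $R\ge1$ and $a\in V_1$, define the averaging operator
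\[
S_aw(y)=\frac1{|I|}\int_Iw\big(y\cdot(-tRa)\big)\,dt .
\]
For $w\in C_0^\infty(\G)$ and $k\ge1$, the fundamental theorem of calculus gives
\begin{equation}\label{eq:ftc}
w+\sum_{i=1}^k(-1)^i\binom kiS_{ia}w=X_a^k(I_a^kw),
\end{equation}
where
\[
I_a^kw(y)=\frac1{|I|}\int_I\int_{[0,tR]^k}w\big(y\cdot(-(\tau_1+\dots+\tau_k)a)\big)\,d\tau\,dt .
\]

Call $w\in C_0^\infty(\G)$ \emph{admissible} if $w\ge0$ and $\supp w$ misses the half-lines $\{-\tau f_1:\tau\ge0\}$ and $\{-\tau f_1':\tau\ge0\}$.

\begin{Lem}\label{lem:spread}
Let $w$ be admissible, let $a_1,\dots,a_n$ be as in \eqref{eq:Pi}, and let $R$ be large enough. Then $I^k_{a_l}S_{a_{l-1}}\cdots S_{a_1}w\in C_0^\infty(\Gp)$ for $1\le l\le n$ and $k\ge1$. Moreover,
\[
0\le S_{a_n}\cdots S_{a_1}w\le CR^{-Q}\,\one_{\{R/C\le\|y\|\le CR\}},
\]
where $C$ does not depend on $R$.
\end{Lem}

\begin{proof}
The operators $S_a$ and $I_a^k$ move supports along the half-lines $\tau\mapsto x\cdot(\tau a)$, $\tau\ge0$. For $a=a_1$ and $x\in\supp w$, these half-lines miss $0$ by admissibility. For large $R$, the first coordinate is at least $cR$ on the support of $S_{a_1}w$, and the later operators can only increase it. This proves the first assertion and the lower bound for $\|y\|$. Finally,
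\[
S_{a_n}\cdots S_{a_1}w(y)=\frac1{|I|^n}\int_{I^n}w\big(y\cdot(\delta_R\Pi(t))^{-1}\big)\,dt .
\]
This vanishes for $\|y\|>CR$. The substitution $x=\delta_R\Pi(t)$ bounds it by $CR^{-Q}\int w$.
\end{proof}

The same lemma holds with every $f_l$ and $f_l'$ replaced by its negative, because $\delta_{-1}$ is an automorphism. The excluded half-lines for the two choices of sign meet only at $0$. So we can fix functions $w^+$ and $w^-$, admissible for the respective signs, such that
\[
w^++w^-\ge1\qquad\text{on the annulus }A=\{1\le\|y\|\le2\}.
\]

\begin{Prop}\label{prop:blocks}
There is a constant $C_0$ such that the following holds for all large $R$, with
\[
W_R=\one_A-C_0R^{-Q}\,\one_{\{R/C_0\le\|y\|\le C_0R\}} .
\]
\begin{enumerate}
\item There are $\eps>0$, a compact set $\K_R\subset\Gp$ and a constant $C_R$ such that, for every $\Lambda\ge1$, some gap $D_1$ satisfies
\[
D_1(x,y)\ge\Big(W_R(y)-\frac{C_R}\Lambda\one_{\K_R}(y)\Big)\,\om(yx^{-1})\qquad\text{for all }x,y\in\G .
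\]
\item There is a block with $h=0$ and $\inp{\sigma}{\X u}\ge W_R$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) For each $l$, complete $f_l,f_l'$ to a basis of $V_1$, and let $\xi_1,\dots,\xi_m$ be the dual basis. Then $\xi_1(f_l')=0$, and $\xi_i(f_l)=0$ for $i\ge2$. By \eqref{eq:basis} there are constants $\kappa_1,\kappa_2$, independent of $R$, $\eps$ and $\Lambda$, such that the functions
\[
\om_l'=\kappa_1\om_{\xi_1},\qquad\om_l=\kappa_1(\om_{\xi_2}+\dots+\om_{\xi_m})
\]
satisfy $\om\le\om_l+\om_l'\le\kappa_2\om$. Put $w_0=w^+$ and $w_l=\kappa_2(S_{f_l}+S_{f_l'})w_{l-1}\ge0$. Evaluating the functions $w$ at $y$ and the functions $\om$ at $yx^{-1}$, we have
\begin{equation}\label{eq:step}
(w_{l-1}-S_{f_l}w_{l-1})\,\om_l+(w_{l-1}-S_{f_l'}w_{l-1})\,\om_l'\ \ge\ (w_{l-1}-w_l)\,\om .
\end{equation}
By \eqref{eq:ftc} with $k=1$ and Lemma \ref{lem:spread}, the left hand side is a sum of $m$ terms $X_eb(y)\,\om_\xi(yx^{-1})$ with $\xi(e)=0$ and $b\in C_0^\infty(\Gp)$. The functions $b$ depend on $R$, but not on $\eps$ or $\Lambda$.

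We do the same for $w^-$, with the opposite directions. Let $\K_R$ be the union of the supports of all the functions $b$ that occur, and fix $\eps<\min_{\K_R}|y|$. Add the inequalities \eqref{eq:step} over $l=1,\dots,n$ and over both signs. The right hand sides telescope, and by Lemma \ref{lem:spread} their sum is at least $W_R\,\om$ if $C_0$ is large. By Lemma \ref{lem:osc}, the sum of the left hand sides differs from a gap by at most $C_R\Lambda^{-1}\one_{\K_R}\,\om$.

(2) Let $e\in V_1\setminus\{0\}$ and $\psi\in C_0^\infty(\Gp)$. Choose $f\in V_1$ independent of $e$, and $\xi\in V_1^*$ with $\xi(f)=1$ and $\xi(e)=0$. Let $\sigma=\cu_{f,e}\psi$, and let $u\in C_0^\infty(\Gp)$ be equal to $\xi\circ\pi$ near $\supp\sigma$. Then $\X u$ is constant near $\supp\sigma$. Hence $(u,\sigma,0)$ is a block, and $\inp{\sigma}{\X u}=\xi(\sigma)=X_e^s\psi$.

It is thus enough to find a finite sum of functions $X_e^s\psi$ which is at least $W_R$. Put
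\[
v_0=w^+,\qquad v_l=\sum_{i=1}^s(-1)^{i+1}\binom siS_{if_l}v_{l-1}.
\]
By \eqref{eq:ftc} with $k=s$ and Lemma \ref{lem:spread}, each $v_{l-1}-v_l$ has the required form. The sum of these differences is $w^+-v_n$, and Lemma \ref{lem:spread} bounds $|v_n|$. Adding the corresponding sum for $w^-$ proves the claim.
\end{proof}

We now add up all dyadic dilates of a gap. For $x,y\in\Gp$, put
\begin{align*}
D^\sharp(x,y)&=\sum_{j\in\Z}2^{j\mu}D(\delta_{2^j}x,\delta_{2^j}y),\\
\Theta(x,y)&=\max\big\{\|x\|^{-\mu},\|y\|^{-\mu}\big\}\,\min\big\{1,|\delta_{1/\|y\|}(x-y)|^2\big\}.
\end{align*}
The sum is locally finite. The next proposition is where we use the inequality $\mu<Q-2s$.

\begin{Prop}\label{prop:positive}
There is a gap $D$ such that $D^\sharp\ge\Theta$ on $\Gp\times\Gp$.
\end{Prop}

\begin{proof}
Both functions are multiplied by $2^{-\mu}$ when $\delta_2$ is applied to $x$ and $y$. So we may assume that $y\in A$, and then
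\[
\Theta(x,y)\approx\max\{1,\|x\|^{-\mu}\}\min\{1,|x-y|^2\}.
\]
Let $D_1$ be as in Proposition \ref{prop:blocks}. The negative term of $W_R(\delta_{2^j}y)$ occurs only when $2^j\approx R$, hence for a number of indices $j$ that is bounded independently of $R$. From \eqref{eq:omscale} we get
\begin{equation}\label{eq:D1}
D_1^\sharp(x,y)\ge\Big(1-CR^{\mu+2s-Q}-\frac{C_R'}\Lambda\Big)\,\om(yx^{-1}),
\end{equation}
where $C$ is independent of $R$ and $\Lambda$, and $C'_R$ is independent of $\Lambda$. Similarly, the block $(u,\sigma,0)$ of Proposition \ref{prop:blocks}(2) satisfies
\begin{equation}\label{eq:k}
k(x):=\sum_j2^{j\mu}\inp{\sigma}{\X u}(\delta_{2^j}x)\ge1-CR^{\mu-Q}\qquad\text{for }x\in A .
\end{equation}
Fix first $R$ and then $\Lambda$ so large that the bracket in \eqref{eq:D1} and the right hand side of \eqref{eq:k} are at least $1/2$. Then $D_1^\sharp(x,y)\ge c\min\{1,|x-y|^2\}$, and by scaling $k(x)\approx\|x\|^{-\mu}$ on $\Gp$.

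The gap $D_2$ of the second block satisfies
\[
D_2^\sharp(x,y)=k(x)-\sum_j2^{j\mu}\inp{\sigma(\delta_{2^j}x)}{(\X u)(\delta_{2^j}y)} .
\]
For $y\in A$ only a fixed finite set of indices contributes to the last sum, which is therefore bounded. Hence there is $r_0\in(0,1)$ such that $D_2^\sharp(x,y)\ge c\|x\|^{-\mu}$ for $\|x\|\le r_0$. For $\|x\|\ge r_0$ we have $|D_2^\sharp(x,y)|\le C\min\{1,|x-y|^2\}$, since $D_2^\sharp$ is bounded there and vanishes to second order on the diagonal. For large $\kappa$ it follows that $\kappa D_1^\sharp+D_2^\sharp\ge c\,\Theta$, and we take $D=(\kappa D_1+D_2)/c$.
\end{proof}

\subsection{Convex extension}
The next lemma is a scale invariant form of a known extension procedure; compare \cite{Gho,SY,MS}.

\begin{Lem}\label{lem:ext}
Let $p,\lambda>1$, and let $\M$ be a smooth submanifold of $\R^k\setminus\{0\}$, closed in $\R^k\setminus\{0\}$, with $\lambda\M=\M$. Let $H:\M\to\R$ and $\Sigma:\M\to\R^k$ be smooth, with $H(\lambda z)=\lambda^pH(z)$ and $\Sigma(\lambda z)=\lambda^{p-1}\Sigma(z)$. Assume that
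\begin{equation}\label{eq:breg}
H(w)-H(z)-\inp{\Sigma(z)}{w-z}\ge c\,(|z|+|w|)^{p-2}|z-w|^2\qquad\text{for }z,w\in\M .
\end{equation}
Then there is $F\in C^1(\R^k)\cap C^\infty(\R^k\setminus\{0\})$ such that $F(\lambda z)=\lambda^pF(z)$, $D^2F(z)\approx|z|^{p-2}\,\mathrm{Id}$, and $DF=\Sigma$ on $\M$.
\end{Lem}

\begin{proof}
Subtracting a small multiple of $|z|^p$ from $H$, and its gradient from $\Sigma$, preserves \eqref{eq:breg} with a smaller $c$. We can add this multiple back at the end. So it suffices to find $F\in C^\infty(\R^k\setminus\{0\})$ with the stated scaling, with $D^2F\ge0$, and with $DF=\Sigma$ on $\M$. The upper bound for $D^2F$ and the $C^1$ regularity at $0$ then follow from the scaling. The estimates below are uniform because $\R^k\setminus\{0\}$ is compact modulo multiplication by $\lambda$.

For small $t$, the nearest point projection $z\mapsto z^*\in\M$ is smooth on the set $U_t=\{z:\dist(z,\M)<t|z|\}$. There we define
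\[
F_1(z)=H(z^*)+\inp{\Sigma(z^*)}{z-z^*}+\kappa|z^*|^{p-2}|z-z^*|^2 .
\]
By \eqref{eq:breg}, the differential of $H$ is the tangential part of $\Sigma$. Hence $F_1=H$ and $DF_1=\Sigma$ on $\M$. By \eqref{eq:breg} again, $D^2F_1$ is positive definite on the tangent spaces of $\M$. At $z\in\M$, the last term contributes $2\kappa|z|^{p-2}$ times the normal projection to $D^2F_1$. So we can fix $\kappa$ and $t_0\in(0,1)$ such that $D^2F_1>0$ on $U_{t_0}$.

We claim that, for small $t$,
\begin{equation}\label{eq:support}
F_1(w)-F_1(z)-\inp{DF_1(z)}{w-z}\ge0\qquad\text{for all }z,w\in U_t .
\end{equation}
If $|z-w|\le t_0|z|/4$, the segment from $z$ to $w$ lies in $U_{t_0}$, and the claim follows. Otherwise, \eqref{eq:breg} bounds the same expression for $z^*,w^*$ from below by $c(|z|+|w|)^p$, with $c$ independent of $t$. Passing from $z^*,w^*$ to $z,w$ changes it by at most $Ct(|z|+|w|)^p$. This proves \eqref{eq:support}.

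Letting $w\to0$ in \eqref{eq:breg} gives $H(z)-\inp{\Sigma(z)}{z}\le-c|z|^p$ on $\M$. For small $t$, a bound of the same form holds for $F_1(z)-\inp{DF_1(z)}{z}$ on $U_t$, while $|DF_1(z)|\le C|z|^{p-1}$. Therefore
\[
F_2(w)=\sup_{z\in U_t}\big(F_1(z)+\inp{DF_1(z)}{w-z}\big)
\]
is a finite convex function on $\R^k$. It has the required scaling, and $F_2=F_1$ on $U_t$ by \eqref{eq:support}.

Let $\chi_0$ be a smooth probability density on the $k\times k$ matrices, supported near the identity, and put $F_3(z)=\int F_2(Bz)\chi_0(B)\,dB$. This function is convex and has the required scaling. It is smooth for $z\neq0$, since $B\mapsto Bz$ is then a submersion. As the support of $\chi_0$ shrinks, $F_3\to F_1$ in $C^2_\loc(U_t)$. Finally, choose a smooth function $\chi$ on $\R^k\setminus\{0\}$ which is supported in $U_{t/2}$, equals $1$ near $\M$, and satisfies $\chi(\lambda z)=\chi(z)$. Put
\[
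F=\chi F_2+(1-\chi)F_3 .
\]
Outside $\supp\chi$ we have $F=F_3$. On $\supp\chi$ we have $D^2F>0$ once the support of $\chi_0$ is small enough. Since $F=F_1$ near $\M$, the proof is complete.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:sing} and Corollary \ref{cor:class}}

\begin{proof}[Proof of Theorem \ref{thm:sing}]
Let $(u,\sigma,h)$ be a block whose gap $D$ is as in Proposition \ref{prop:positive}. Put $\gamma=1-\mu/p$ and $p'=p/(p-1)$, and for $j\in\Z$ let
\[
u_j=2^{-j\gamma}u\circ\delta_{2^j},\qquad\sigma_j=2^{j\mu/p'}\sigma\circ\delta_{2^j},\qquad h_j=2^{j\mu}h\circ\delta_{2^j}.
\]
These triples are blocks, and the sum of their gaps is $D^\sharp$.

\emph{Step 1: Reduction to finitely many components.} As in Assouad's embedding theorem \cite{Ass}, we let widely separated scales share the same coordinates. For a large integer $M$, define on $\Gp$
\[
U=\Big(\sum_{j\equiv i\ (\mathrm{mod}\ M)}u_j\Big)_{i=1}^{M},\qquad
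\Sigma=\Big(\sum_{j\equiv i\ (\mathrm{mod}\ M)}\sigma_j\Big)_{i=1}^{M},\qquad H=\sum_{j\in\Z}h_j,\qquad P=\X U .
\]
From now on, $N$ is the number of components of $U$. These maps are smooth, and $\dvh\Sigma=0$ in $\Gp$. Composition with $\delta_\varrho$, where $\varrho=2^M$, multiplies $U$, $P$, $\Sigma$ and $H$ by $\varrho^\gamma$, $\varrho^{-\mu/p}$, $\varrho^{-\mu/p'}$ and $\varrho^{-\mu}$ respectively. In particular,
\begin{equation}\label{eq:upper}
|U(x)|\le C\|x\|^\gamma,\qquad|P(x)|\le C\|x\|^{-\mu/p},\qquad|\Sigma(x)|\le C\|x\|^{-\mu/p'} .
\end{equation}

The $j$-th block is supported where $\|x\|\approx2^{-j}$. For large $M$, distinct blocks in the same residue class have disjoint supports, so
\[
H(y)-H(x)-\inp{\Sigma(x)}{P(y)-P(x)}=D^\sharp(x,y)-\sum_{\substack{j\equiv l\ (\mathrm{mod}\ M)\\ j\ne l}}\inp{\sigma_j(x)}{\X u_l(y)} .
\]
The number of nonzero terms in the last sum is bounded independently of $M$. For such a term, $\|x\|\approx2^{-j}$, $\|y\|\approx2^{-l}$ and $|j-l|\ge M$. For large $M$ this gives $\Theta(x,y)\approx2^{\mu\max\{j,l\}}$. The absolute value of the term is therefore at most
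\[
C\,2^{j\mu/p'+l\mu/p}\le C\,2^{-M\mu\min\{1/p,1/p'\}}\,\Theta(x,y),
\]
with $C$ independent of $M$. We fix $M$ so large that
\begin{equation}\label{eq:final}
H(y)-H(x)-\inp{\Sigma(x)}{P(y)-P(x)}\ge\tfrac12\Theta(x,y)\qquad\text{for all }x,y\in\Gp .
\end{equation}

\emph{Step 2: The integrand.} Adding \eqref{eq:final} for $(x,y)$ and for $(y,x)$ gives
\[
\inp{\Sigma(x)-\Sigma(y)}{P(x)-P(y)}\ge\tfrac12\Theta(x,y).
\]
Hence $P$ is an injective immersion. Letting $\|x\|\to\infty$ and using \eqref{eq:upper}, we find that $|P(y)|\approx\|y\|^{-\mu/p}$. So $P$ is a proper embedding of $\Gp$ into $\R^{N\times m}\setminus\{0\}$, and its image $\M$ is invariant under multiplication by $\lambda=\varrho^{\mu/p}$. Moreover,
\[
\big(|P(x)|+|P(y)|\big)^{p-2}|P(x)-P(y)|^2\le C\,\Theta(x,y).
\]
Indeed, by scaling we may assume that $1\le\|y\|\le\varrho$. For $x$ near $y$ the inequality follows from the smoothness of $P$. For the other $x$, we bound the left hand side by $(|P(x)|+|P(y)|)^p$.

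Thus $H\circ P^{-1}$ and $\Sigma\circ P^{-1}$ satisfy the hypotheses of Lemma \ref{lem:ext}, which gives a convex integrand $F$ with $DF(\X U)=\Sigma$ in $\Gp$. After multiplying $F$ and $\Sigma$ by a constant, we have \eqref{eq:Fp}.

\emph{Step 3: Minimality.} Since $\mu<Q$, \eqref{eq:upper} shows that $U,P\in L^p_\loc(\G)$ and $\Sigma\in L^{p'}_\loc(\G)$. The identities $\X U=P$ and $\dvh\Sigma=0$ extend across the origin in the sense of distributions. To see this, multiply a test function by a cutoff which vanishes on $B_r(0)$ and equals $1$ outside $B_{2r}(0)$. The terms containing the gradient of the cutoff are $O(r^{Q-\mu/p})$ and $O(r^{Q-1-\mu/p'})$ respectively, and both tend to zero because $\mu<Q-2$. Hence $U\in HW^{1,p}_\loc(\G,\R^N)$. For every compactly supported $\varphi\in HW^{1,p}$, convexity gives
\[
\int\big(F(\X U+\X\varphi)-F(\X U)\big)\dx\ge\int\inp{\Sigma}{\X\varphi}\dx=0 .
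\]
So $U$ is a local minimizer in $\G$, and it satisfies \eqref{eq:rate}.

\emph{Step 4: Smoothness of $F$ for $p=2$.} In this case $F(z)\ge|z|^2/2$ and $F(0)=0$. Let $\Xi$ be a smooth even convex function on $\R$ with $\Xi(t)=|t|$ for $|t|\ge1/2$. Put $q(z)=1+|z|^2/4$ and
\[
\widetilde F=F+q+\Xi(F-q).
\]
Then $\widetilde F=2q$ near $0$ and $\widetilde F=2F$ outside a compact set. So $\widetilde F$ is smooth and has bounded Hessian. Since $|\Xi'|\le1$, we also have $D^2\widetilde F\ge(1+\Xi')D^2F+(1-\Xi')D^2q\ge\mathrm{Id}$. Because $|P(x)|\to\infty$ as $x\to0$, we have $D\widetilde F(\X U)=2\Sigma$ almost everywhere in a small ball $B_r(0)$. As in Step 3, $U$ is a local minimizer for $\widetilde F$ in this ball. The map $r^{-1}U\circ\delta_r$ then has all the required properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:class}]
We have $d-2=\sum_{k=1}^s(k\,m_k-2)$. The terms with $k\ge2$ are nonnegative. Moreover, $m_1=1$ forces $s=1$, and $m_1=2$ forces $m_2\le1$. So $d\le2$ exactly for the types $(1)$, $(2)$, $(2,1)$. Similarly, $d=3$ exactly for $(3)$, $(3,1)$, $(2,1,1)$, and $d=4$ exactly for $(4)$, $(4,1)$, $(3,1,1)$. This gives the lists of groups.

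We may assume that $\alpha<1$ in Theorem \ref{thm:decay}. If $d\le2$, then $2s+\alpha>Q$, and $\X u$ is locally H\"older continuous by Campanato's criterion. If $d\ge3$, then $2s+\alpha<Q$, and \eqref{eq:decay} gives
\[
|(\X u)_{B_r}-(\X u)_{B_{2r}}|\le Cr^{(2s+\alpha-Q)/2}
\]
locally uniformly. Summing over dyadic radii, we get the same bound for $|(\X u)_{B_r}|$, and so $\int_{B_r}|\X u|^2\dx\le Cr^{2s+\alpha}$. For $d\in\{3,4\}$, \eqref{eq:poin} and Campanato's criterion now give $u\in C^{0,\beta}_\loc$ with $\beta=2-d/2+\alpha/2$.

Conversely, let $2-d/2<\gamma<1$. Theorem \ref{thm:sing}, with $p=2$ and $\mu=2-2\gamma$, gives a nonconstant minimizer with $u\circ\delta_\varrho=\varrho^\gamma u$. If $\gamma>0$, this minimizer is not in $C^{0,\beta}$ near $0$ for any $\beta>\gamma$. This proves the remaining assertions in (2) and (3). If $d\ge5$, we can take $\gamma<0$, and then $u$ is unbounded near $0$.
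\end{proof}

\end{document}
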